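\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbf G}
\newcommand{\bA}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fl}{\mathfrak l}
\newcommand{\hg}{\hat{\mathfrak g}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[The optimal exponent in positive characteristic]{The optimal exponent for adelic equidistribution and property $(\tau)$ in positive characteristic}
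\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the best exponent, depending only on the type of the group, in the equidistribution of translated adelic diagonals over a global function field. The result holds for all simply connected, absolutely almost simple groups in all characteristics. It follows from a sharp form of property $(\tau)$, in which the decay of automorphic matrix coefficients is governed by the subregular nilpotent orbit of the dual group.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

A closed orbit of a maximal semisimple subgroup in an arithmetic quotient is expected to be equidistributed up to an error which is a negative power of its volume. In characteristic zero, theorems of this kind were proved by Einsiedler, Margulis and Venkatesh~\cite{EMV} and, for adelic orbits, by Einsiedler, Margulis, Mohammadi and Venkatesh~\cite{EMMV}. Mohammadi and Tamam~\cite{MT} proved one for translates of a diagonal orbit over a function field. The purpose of this paper is to find the best exponent in their theorem.

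Let $F$ be a global function field with ring of adeles $\bA$, and let $\G$ be a simply connected, absolutely almost simple group over $F$. No assumption is made on the characteristic. Put $G=\G(\bA)$, $Z=G/\G(F)$ and $X=Z\times Z$, and denote the invariant probability measures on $Z$ and $X$ by $m$ and $m_X$. Every translate of the diagonal in $X$ has the form
\[
Y_g=\{(z,gz):z\in Z\},\qquad g\in G.
\]
Let $\mu_g$ be the image of $m$ on $Y_g$.

Fix a compact open subgroup $K=\prod_vK_v$ of $G$ in which every $K_v$ is a special maximal compact subgroup. If $\G$ is split, we take the integral points of the Chevalley model. Up to a constant factor, the volume used in~\cite{EMMV,MT} is
\[
\vol(Y_g)=[K:K\cap g^{-1}Kg].
\]
By a \emph{level} we mean an open subgroup $J=\prod_vJ_v$ of $K$. Define $\kappa$ in terms of the absolute type of $\G$ as follows.
\begin{equation}\label{eq:table}
\renewcommand{\arraystretch}{1.4}
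\begin{array}{c|ccccccccc}
&A_n&B_n\ (n\ge3)&C_n\ (n\ge2)&D_n\ (n\ge4)&E_6&E_7&E_8&F_4&G_2\\ \hline
\kappa&\frac1{2n}&\frac1{2n-1}&\frac1{2n}&\frac1{2n-2}&\frac18&\frac19&\frac3{29}&\frac2{11}&\frac3{10}
\end{array}
\end{equation}

Our main result reads as follows.

\begin{theorem}\label{thm:main}
Let $\eps>0$. For every $g\in G$, every level $J$, and every bounded $J\times J$-invariant function $f$ on $X$,
\[
\Bigl|\int f\,d\mu_g-\int f\,dm_X\Bigr|\ll\vol(Y_g)^{-\kappa+\eps}\,[K:J]^{5/2}\|f\|_\infty .
\]
The implied constant depends only on $X$, $K$ and $\eps$.
\end{theorem}

The factor $[K:J]^{5/2}\|f\|_\infty$ may be replaced by an adelic Sobolev norm, see Remark~\ref{rem:sobolev}. In \cite[Thm.~1.1]{MT} the exponent is not explicit, and it depends on $F$ when $X$ is not compact. That theorem also excludes types $B_n$, $C_n$, $F_4$ in characteristic $2$ and type $G_2$ in characteristic $3$.

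We obtain Theorem~\ref{thm:main} from an estimate which also takes account of the direction of $g$. Let $\rho$ be the half sum of the positive absolute roots of $\G$, and let $2\eta$ be the dominant neutral element of a \emph{subregular} $\mathfrak{sl}_2$-triple in the dual Lie algebra. Let $y(g)$ be the adelic Cartan projection of $g$, let $\varphi_\nu$ be the spherical function with parameter $\nu$, and put $\Xi=\varphi_0$; see \S\ref{sec:notation}. We write $\Av_J$ for averaging over $J$, and $\|\cdot\|_0$ for the operator norm on the space $L^2_0(Z)$ of functions with mean zero.

\begin{theorem}[Sharp property $(\tau)$]\label{thm:tau}
For every $g\in G$ and every level $J$,
\[
\|\Av_J\,g\,\Av_J\|_0\le[K:J]^2\,\Xi(g)\,e^{\ip{\eta}{y(g)}}.
\]
In particular, for every place $v$, the matrix coefficients of smooth vectors in $L^2_0(Z)$ belong to $L^p(\G(F_v))$ for all $p>1/\kappa$.
\end{theorem}

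These rates cannot be improved for any type over any field $F$.

\begin{theorem}\label{thm:sharp}
Assume that $\G$ is split over $F$.
\begin{enumerate}
\item For every $g\in G$ we have $\|\Av_K\,g\,\Av_K\|_0=\varphi_\eta(g)$, and this number is $\gg_\eps\vol(Y_g)^{-\eps}\,\Xi(g)e^{\ip{\eta}{y(g)}}$.
\item If $\kappa'>\kappa$, there exists $f\in C_c^\infty(X)$ so that $\vol(Y_g)^{\kappa'}|\mu_g(f)-m_X(f)|$ is unbounded on $G$.
\end{enumerate}
\end{theorem}

Thus $\kappa$ is the optimal exponent depending only on the type. It is also optimal for each individual group of type $B_n$ $(n\geq 3)$, $E_8$, $F_4$ or $G_2$, see Remark~\ref{rem:forms}. We do not determine the best exponent for every non-split form, and it can be larger than $\kappa$. For the norm one group of a division algebra of prime degree it is $1/2$, by \cite{BR,LL}.

\medskip

Several of the numbers $1/\kappa$ are familiar from the local problem of finding the slowest decay among all non-trivial unitary representations, see \cite{Li,LZ,Oh,LS,Sa}. For $\mathrm{SL}_n$ $(n\ge3)$ and $\mathrm{Sp}_{2n}$ $(n\geq2)$, Oh's local bounds~\cite{Oh} already give the rate in Theorem~\ref{thm:tau}; over number fields they were applied to Hecke points and adelic mixing in \cite{COU,GMO}. Type $A_1$ is Drinfeld's theorem~\cite{Dr}. Local bounds cannot suffice in general, since they give nothing at places where $\G$ has rank one.

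On the global side, Gaitsgory, V.~Lafforgue and Raskin~\cite{GLR} have recently proved the Arthur--Ramanujan conjecture for everywhere unramified cusp forms, and the preprint~\cite{OAI} treats the unramified components of cusp forms of any level on split groups. We do not use these results. Theorem~\ref{thm:tau} concerns all forms of $\G$, the whole spectrum, and all places, including those where the group or the representation is ramified.

Unlike the proof in~\cite{MT}, ours is not dynamical. It uses the Galois parameters of V.~Lafforgue~\cite{VL} and Genestier--Lafforgue~\cite{GL}. The idea of comparing their Frobenius weights with the spherical unitary dual is due to Ciubotaru and Harris~\cite{CH}. By purity, the real infinitesimal character of an automorphic representation at a place $v$ has the form $\lambda+h/2$, where $\lambda$ does not depend on $v$ and $h$ comes from the monodromy at $v$. Unitarity at a suitably chosen split place bounds $\lambda$ in terms of the centralizer of $h$ (\S\S\ref{sec:split}--\ref{sec:good}). We show in \S\ref{sec:convex} that this confines $\lambda+h/2$ to the convex hull of the Weyl orbit of $\eta$, unless the monodromy is regular or $\G$ has type $C_n$. The first exception is treated with the Howe--Moore theorem, and the second by the restriction method of Burger and Sarnak~\cite{BS}.

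\section{Notation and preliminaries}\label{sec:notation}

\subsection{The dual Lie algebra}\label{sec:dual}
Let $\Phi$ be the absolute root system of $\G$, let $\fa$ be its real span, and let $W$ be its Weyl group. The fundamental weights $\omega_i\in\fa$ and coweights $\omega_i^\vee\in\fa^*$ are numbered as in Bourbaki. We give $\fa$ the invariant norm for which short roots have squared length $2$, and $\fa^*$ the dual norm.

The dual group $\hat G$ is a complex adjoint group. It has a maximal torus $\hat T$ with Lie algebra $\fa\otimes\C$, and the roots of $\hg=\mathrm{Lie}(\hat G)$ are the $\alpha^\vee$, $\alpha\in\Phi$. Given $Q>1$, every element of $\hat T$ is uniquely of the form $sQ^\lambda$, where $\lambda\in\fa$ and $s$ lies in the maximal compact subgroup $\hat T_c$. Superscripts on $\hg$ denote centralizers.

A \emph{triple} will mean an $\mathfrak{sl}_2$-triple $(N,h,N^-)$ in $\hg$, possibly zero, with $h\in\fa$. We refer to~\cite{CM} for nilpotent orbits. If $h$ is dominant, then $h/2=\rho$ when $N$ is regular and $h/2=\eta$ when $N$ is subregular. The vector $\eta$ is fixed by diagram automorphisms, and $-\eta\in W\eta$. Put
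\[
\cC=\operatorname{conv}(W\eta)=\{x\in\fa:\ip{x}{w\omega_i^\vee}\le\ip{\eta}{\omega_i^\vee}\text{ for all $i$ and all }w\in W\}.
\]
For a reductive subalgebra $\fm\supset\fa$ of $\hg$, let $\Phi_\fm$ be the set of $\alpha\in\Phi$ such that $\alpha^\vee$ is a root of $\fm$. With $W_\fm$ and $\rho_\fm$ defined accordingly, put
\begin{equation}\label{eq:zonotope}
C(\fm)=\operatorname{conv}(W_\fm\rho_\fm)=\Bigl\{\textstyle\sum_{\alpha\in\Phi_\fm^+}t_\alpha\alpha:|t_\alpha|\le\frac12\Bigr\}.
\end{equation}

\begin{lemma}\label{lem:closure}
If a triple lies in $\fm$, then $h/2\in C(\fm)$. If $N$ is not regular in $\hg$, then $h/2\in\cC$.
\end{lemma}

\begin{proof}
In a finite dimensional representation, the largest eigenvalue of $h$ is the largest $k$ with $N^k\ne0$. This cannot increase when $N$ degenerates. Hence $h\in\operatorname{conv}(W_\fm h')$ whenever $N$ lies in the closure of the orbit of $N'$ in $\fm$. It remains to recall that the regular orbit is dense in the nilpotent cone, and that in $\hg$ the subregular orbit is dense in its complement.
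\end{proof}

Put $\xi=\rho-\eta$. In types $A_n$, $B_n$, $C_n$, $D_n$ this equals, respectively,
\[
\tfrac12(\omega_{\lfloor(n+1)/2\rfloor}+\omega_{\lceil(n+1)/2\rceil}),\qquad\omega_{n-1},\qquad\omega_n,\qquad\omega_{n-2}.
\]
It is $\omega_4$ in types $E_6,E_7,E_8$, and $\omega_2$ in types $F_4,G_2$. In the basis of simple roots we have
\begin{equation}\label{eq:coordinates}
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|l|l}
&\rho&\xi\\ \hline
G_2&(5,3)&(3,2)\\
F_4&(8,15,21,11)&(3,6,8,4)\\
E_6&(8,11,15,21,15,8)&(2,3,4,6,4,2)\\
E_7&(17,\frac{49}2,33,48,\frac{75}2,26,\frac{27}2)&(4,6,8,12,9,6,3)\\
E_8&(46,68,91,135,110,84,57,29)&(10,15,20,30,24,18,12,6)
\end{array}
\end{equation}
Comparison with~\eqref{eq:table} shows that
\begin{equation}\label{eq:kappa}
\kappa=\min_i\frac{\ip{\xi}{\omega_i^\vee}}{\ip{2\rho}{\omega_i^\vee}};
\end{equation}
in the classical types the minimum occurs at $i=1$. So $\kappa$ is the largest number such that $\ip\xi y\ge\kappa\ip{2\rho}y$ for all dominant $y\in\fa^*$.

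\subsection{Spherical functions}
Let $v$ be a place with residue cardinality $q_v$, and put $G_v=\G(F_v)$. Choose a maximal $F_v$-split torus whose apartment contains the vertex fixed by $K_v$, and a minimal parabolic subgroup $M_vU_v$ whose Levi factor centralizes this torus. The real cocharacter space of the torus is then a subspace of $\fa^*$, compatibly with dominance. For $a\in M_v$, define $H(a)$ in this subspace by $e^{\ip\chi{H(a)}}=|\chi(a)|_v$ for all rational characters $\chi$ of $M_v$. Extend $H$ to $G_v=U_vM_vK_v$ by $H(uak)=H(a)$.

Every $g\in G_v$ lies in some $K_vaK_v$ with $H(a)$ dominant, and we put $y(g)=H(a)$. For $\nu\in\fa$, let
\[
\varphi_\nu(g)=\int_{K_v}e^{\ip{\nu+\rho}{H(kg)}}\,dk,\qquad\Xi=\varphi_0,\qquad\psi_\nu(g)=\Xi(g)e^{\ip\nu{y(g)}}.
\]
If $\nu$ is dominant, then by \cite[4.4.4]{BT}
\begin{equation}\label{eq:triangle}
\ip\nu{H(kg)}\le\ip\nu{y(g)},\qquad\ip\nu{y(gg')}\le\ip\nu{y(g)+y(g')}.
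\end{equation}
We will use the following standard estimates, in which $\nu$ is dominant and the constants are independent of $v$:
\begin{equation}\label{eq:local}
\begin{gathered}
[K_v:K_v\cap g^{-1}K_vg]\asymp e^{\ip{2\rho}{y(g)}},\\
e^{\ip{\nu-\rho}{y(g)}}\ll\varphi_\nu(g)\le\psi_\nu(g)\ll_\eps e^{\ip{\nu-(1-\eps)\rho}{y(g)}}.
\end{gathered}
\end{equation}
The first follows from the formula for the volume of a double coset~\cite{Mac}. The lower bound for $\varphi_\nu(a)$ is the contribution of $K_v\cap aK_va^{-1}$ to the integral. For the last bound, use $\Xi\le\varphi_{\eps\rho}$ and Macdonald's formula~\cite{Mac}, noting that the $c$-function is bounded at the Weyl conjugates of $\eps\rho$ uniformly in $v$.

For $g\in G$, we define $H(g)$ and $y(g)$ by summing over all places, and $\varphi_\nu$, $\Xi$, $\psi_\nu$ by taking products. If $g_v\notin K_v$, then $\ip{2\rho}{y(g_v)}\ge\log q_v$. Hence $C^{\#\{v:\,g_v\notin K_v\}}\ll_{C,\eps}e^{\eps\ip\rho{y(g)}}$ for any $C\geq1$. Therefore \eqref{eq:local} remains true on $G$, up to factors $O_\eps(e^{\eps\ip\rho{y(g)}})$. Together with~\eqref{eq:kappa}, this gives
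\begin{equation}\label{eq:adelic}
\vol(Y_g)^{-\eps}\psi_\eta(g)\ll_\eps\varphi_\eta(g)\le\psi_\eta(g)\ll_\eps\vol(Y_g)^{-\kappa+\eps}\qquad(g\in G).
\end{equation}

The next lemma is the spectral radius argument of Cowling, Haagerup and Howe~\cite{CHH}, with a weight.

\begin{lemma}\label{lem:radius}
Let $\theta\in\fa$ be dominant, with $-\theta\in W\theta$. Let $\pi$ be a unitary representation of $G_v$. Suppose that for each $u$ in a dense set of vectors there is $D$ with
\[
|\ip{\pi(g)u}u|\ll_u(1+|y(g)|)^D\psi_\theta(g)\qquad(g\in G_v).
\]
Then $\|\Av_{J_v}\pi(g)\Av_{J_v}\|\le[K_v:J_v]^2\psi_\theta(g)$ for all $g\in G_v$ and all open subgroups $J_v\subset K_v$.
\end{lemma}

\begin{proof}
We have $\psi_\theta(g^{-1})=\psi_\theta(g)$. By~\eqref{eq:triangle} and the functional equation of $\Xi$,
\[
\int_{K_v}\psi_\theta(g_1kg_2)\,dk\le\psi_\theta(g_1)\psi_\theta(g_2).
\]
Let $B=\Av_{J_v}\pi(g)\Av_{J_v}$ and $b=[K_v:J_v]^2\psi_\theta(g)$. The uniform probability measure on $J_vgJ_v$ is at most $[K_v:J_v]^2$ times the one on $K_vgK_v$. Therefore $\ip{(B^*B)^nu}u\ll_{u,g}n^Db^{2n}$ for $n\geq1$. The spectral measure of $u$ for $B^*B$ is thus supported in $[0,b^2]$, and density gives $\|B\|\le b$.
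\end{proof}

\subsection{Constituents}\label{sec:constituents}
By the spectral decomposition \cite[Ch.~V, VI]{MW}, $L^2(Z)$ is a direct integral of irreducible unitary representations $\pi=\bigotimes\pi_v$, each of which is a subquotient of a representation parabolically induced from a cuspidal representation of a Levi subgroup. We call them the \emph{constituents}. Parabolic induction is always normalized.

If $G_v$ is not compact, then $L^2_0(Z)$ has no non-zero $G_v$-invariant vector, by strong approximation~\cite{Pr}. Discarding a null set, we assume that every constituent of $L^2_0(Z)$ is non-trivial at every such place.

\section{Deduction of Theorem~\ref{thm:main} from Theorem~\ref{thm:tau}}

\begin{lemma}\label{lem:orbits}
For every level $J$ we have $\sum_Om(O)^{1/2}\ll[K:J]^{1/2}$, where $O$ runs over the $J$-orbits in $Z$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz we may assume $J=K$. Let $t$ be a uniformizer at some place, and let $\chi$ run over the dominant cocharacters of a maximal $F$-split torus. By reduction theory (\cite{Ha1}, \cite[I.2.1]{MW}), there is a compact set $\Omega=K\Omega\subset G$ so that the images $Z_\chi$ of the sets $\Omega\chi(t)$ cover $Z$, and $m(Z_\chi)\ll|t|^{\ip{2\rho}\chi}$. Each $Z_\chi$ is a union of boundedly many $K$-orbits, and $\sum_\chi|t|^{\ip\rho\chi}$ converges.
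\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $f=\sum_O1_O\otimes f_O$, where $O$ runs over the $J$-orbits. Each $f_O$ is $J$-invariant and $\|f_O\|_2\le\|f\|_\infty$. Hence
\begin{align*}
|\mu_g(f)-m_X(f)|&\le\sum_O\Bigl|\int1_O(z)f_O(gz)\,dm(z)-m(O)\int f_O\,dm\Bigr|\\
&\le\|\Av_J\,g\,\Av_J\|_0\,\|f\|_\infty\sum_Om(O)^{1/2}\\
&\ll\psi_\eta(g)\,[K:J]^{5/2}\|f\|_\infty,
\end{align*}
by Theorem~\ref{thm:tau} and Lemma~\ref{lem:orbits}. Now apply~\eqref{eq:adelic}.
\end{proof}

\begin{remark}\label{rem:sobolev}
In the notation of \cite[\S7.1]{MT}, write $f\in C_c^\infty(X)$ as $\sum_{\underline m}\operatorname{pr}[\underline m]f$. The term indexed by $\underline m$ has a level of index $\ll\|\underline m\|^{O(1)}$, and its supremum is $\ll\|\underline m\|^{-(d-d_0)/2}\mathcal S_d(f)$ by the Sobolev inequality. Summing, we get $|\mu_g(f)-m_X(f)|\ll\vol(Y_g)^{-\kappa+\eps}\mathcal S_d(f)$ for large $d$.
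\end{remark}

\section{Unitary spherical representations at a split place}\label{sec:split}

In this section $w$ is a place where $\G$ is split and $K_w$ is hyperspecial, and $q=q_w$. For $x\in\hat T$, let $\pi(x)$ be the irreducible spherical representation of $G_w$ with Satake parameter $x$. If $\nu$ is a real or complex linear combination of rational characters of a Levi subgroup, we write $\chi_\nu$ for the corresponding unramified character $e^{\ip\nu{H(\cdot)}}$.

We recall the structure of $\pi(x)$. Its Aubert dual $\pi(x)^\#$ is generic \cite{BM1,ChS}. It therefore equals its standard module $\Ind_P^{G_w}(\tau^\#\otimes\chi_\nu)$, where $\tau^\#$ is tempered and $\nu$ is real and strictly dominant for $P$ \cite{BM1,CS,dCHL}. A tempered representation with Iwahori fixed vectors has infinitesimal character $sq^{h/2}$, for a triple in the dual Lie algebra centralized by some $s\in\hat T_c$ \cite{KL,Re}. These are statements about affine Hecke algebras, so the characteristic plays no role in them. Dualizing back, and replacing $x$ by a $W$-conjugate, we obtain
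\begin{equation}\label{eq:structure}
\pi(x)=\Ind_P^{G_w}(\tau\otimes\chi_\nu),\qquad x=sq^{h/2+\nu},
\end{equation}
where $\tau$ is spherical with parameter $sq^{h/2}$, and the triple is centralized by $s$ and $\nu$.

The proof below is the usual deformation argument for complementary series, cf.~\cite{BM2}.

\begin{proposition}\label{prop:split}
Assume that $\G$ has absolute rank at least $2$. Let $s\in\hat T_c$ and $\lambda\in\fa$, and suppose that $\pi(sq^\lambda)$ is unitarizable and non-trivial. Then $\lambda\in\cC\cap C(\hg^s)$.
\end{proposition}

\begin{proof}
Fix $s$, and let $U$ be the set of all $\lambda$ as in the statement. Unitary spherical parameters form a compact set, and the trivial representation is isolated by property $(T)$. Thus $U$ is compact, and it is enough to consider an extreme point $\lambda$ of its convex hull. Write $\lambda=h/2+\nu$ as in~\eqref{eq:structure}. We claim that $\nu=0$.

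Suppose not, and put $I_t=\Ind_P^{G_w}(\tau\otimes\chi_{t\nu})$. Irreducibility is an open condition, so $I_t=\pi(sq^{h/2+t\nu})$ for $t$ in an open interval containing $1$. Since $I_1$ is Hermitian, so is $I_1^\#$. By the uniqueness of Langlands data, some element normalizing the Levi factor of $P$ fixes $\tau^\#$ and sends $\nu$ to $-\nu$. This element also fixes $\tau$, and $\tau$ is Hermitian. Hence $I_t$ is Hermitian throughout the interval.

Normalize the invariant form on $I_t$ to be $1$ on the standard spherical vector. This vector generates $I_t$, so the form is determined by the spherical function and depends continuously on $t$ in the compact picture. On the vectors fixed by a given compact open subgroup, the form is non-degenerate for all $t$ in the interval and positive for $t=1$. So it is always positive. Thus $h/2+t\nu\in U$ for $t$ near $1$, which contradicts the extremality of $\lambda$.

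We conclude that $\lambda=h/2$ for a triple in $\hg^s$. If $N$ were regular, then $s=1$ and $\pi(sq^\lambda)$ would be trivial. The proposition now follows from Lemma~\ref{lem:closure}.
\end{proof}

\section{Galois parameters and the choice of a good place}\label{sec:good}

Fix a prime $\ell\ne\operatorname{char}(F)$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\C$. Weil groups are denoted by $\mathcal W$, and their norm character by $|\cdot|$. We use the following results of \cite{VL} and \cite{GL}, which hold in all characteristics and for non-split groups; see also \cite[\S2]{GHS}.

\begin{theorem}[V.~Lafforgue, Genestier--Lafforgue]\label{thm:parameters}\leavevmode
\begin{enumerate}
\item Every irreducible smooth representation $\tau$ of a connected reductive group over $F_v$ has a semisimple parameter $\sigma_\tau$, from $\mathcal W_{F_v}$ to the $L$-group. It is compatible with the Satake isomorphism, with unramified twists, and with passage to subquotients of parabolically induced representations.
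\item Every cuspidal representation $\tau$ of a connected reductive group over $F$, with central character of finite order, has a continuous semisimple $\ell$-adic Galois parameter $\sigma$, unramified almost everywhere. For every $v$, the semisimplification of $\sigma|_{\mathcal W_{F_v}}$ is $\sigma_{\tau_v}$.
\end{enumerate}
\end{theorem}

Let $F_0/F$ be the finite Galois extension cut out by the action of the Galois group on $\hat G$. For each $v$, fix $\gamma_v\in\mathcal W_{F_v}$ acting trivially on $F_0$, with $Q_v:=|\gamma_v|>1$. We take $Q_v=q_v$ if $v$ splits completely in $F_0$. For an irreducible representation $\pi_v$ of $G_v$, let $x(\pi_v)\in\hat T/W$ be the class of $\sigma_{\pi_v}(\gamma_v)$, and write
\[
x(\pi_v)=sQ_v^{\Lambda(\pi_v)},\qquad s\in\hat T_c,\quad\Lambda(\pi_v)\in\fa.
\]
Thus $\Lambda(\pi_v)$ is defined up to $W$. By part (1) of the theorem, $x(\pi_v)$ is a continuous function of the cuspidal support of $\pi_v$. It is therefore continuous on the unitary dual~\cite{Ta}.

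\begin{proposition}\label{prop:good}
Let $\pi$ be a constituent of $L^2(Z)$. There is a $W$-orbit $\lambda(\pi)\subset\fa$ so that the following hold for every place $v$.
\begin{enumerate}
\item We have $x(\pi_v)=sQ_v^{\lambda+h/2}$, where $(N,h,N^-)$ is a triple centralized by $s\in\hat T_c$ and by $\lambda\in\lambda(\pi)$.
\item If $\pi$ is a constituent of $L^2_0(Z)$ and $\G$ has absolute rank at least $2$, then moreover $\lambda\in\cC\cap C(\hg^h)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The cuspidal representation from which $\pi$ is induced has an unramified twist with central character of finite order. Theorem~\ref{thm:parameters} thus gives a semisimple parameter $\sigma$ of $\mathcal W_F$, with values in the $L$-group of $\G$, whose local semisimplifications are the $\sigma_{\pi_v}$. The Zariski closure $\cM\subset\hat G$ of $\sigma(\mathcal W_{F_0})$ is reductive.

An irreducible representation $V$ of $\cM$ defines an irreducible lisse Weil sheaf on an open curve. It is the twist, by a character factoring through the degree, of a Galois representation with determinant of finite order \cite[1.3.4, 1.3.14]{De}. The latter is pure of weight zero \cite[Thm.~VII.6]{LL}. Hence there is $\lambda_V\in\R$ so that at almost all places the eigenvalues on $V$ of a Frobenius element $\gamma$ have modulus $|\gamma|^{\lambda_V}$. These numbers add under tensor products. So there is $\lambda\in\mathrm{Lie}(\cM)$, centralized by $\cM$, which acts on each $V$ by $\lambda_V$. Its conjugacy class defines $\lambda(\pi)$.

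Let $N\in\mathrm{Lie}(\cM)$ be the monodromy operator at $v$, and let $u\in\cM$ be the image of $\gamma_v$ in the Frobenius semisimple Weil--Deligne parameter. Then $\operatorname{Ad}(u)N=Q_vN$. We can complete $N$ to an $\mathfrak{sl}_2$-triple in $\mathrm{Lie}(\cM)$ centralized by $u_0=uQ_v^{-h/2}$, see \cite[\S2.1]{GR}. By Deligne's theorem on the monodromy filtration \cite[1.8.4]{De}, all eigenvalues of $u_0$ on $V$ have modulus $Q_v^{\lambda_V}$. Thus $s=u_0Q_v^{-\lambda}$ is a compact element. Conjugating $s$, $\lambda$ and $h$ simultaneously into $\hat T$ and $\fa$ proves (1).

For (2), let $S$ be a maximal torus of $\cM^\circ$ whose Lie algebra contains $h$, and let $S'$ be its intersection with the derived group of $\cM^\circ$. Then $S'$ is a torus and $h\in\mathrm{Lie}(S')$. Assertion (2) depends only on the conjugacy class of the pair $(\lambda,h)$, so we may assume $S\subset\hat T$. We will find a split place whose Frobenius element is in general position relative to $S'$.

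Let $F'/F_0$ be the finite extension with $\mathcal W_{F'}=\sigma^{-1}(\cM^\circ)\cap\mathcal W_{F_0}$, and put $\sigma_0(\gamma)=\sigma(\gamma)|\gamma|^{-\lambda}$ for $\gamma\in\mathcal W_{F'}$. Let $V_0$ be the sum of the irreducible $\cM^\circ$-submodules of $\hg$ on which $\sigma_0$ extends to the Galois group. On any other irreducible submodule, $\sigma_0$ is a twist of a Galois representation by $b^{\deg}$, where $b$ is not an $\ell$-adic unit. No Frobenius element has the eigenvalue $1$ there.

Let $\Delta=\prod(\beta-1)$, where $\beta$ runs over the weights of $S$ in $V_0$ which are non-trivial on $S'$. This function is invariant under the Weyl group of $\cM^\circ$, so it extends to a regular class function on the image of $\cM^\circ$ in $\mathrm{GL}(V_0)$. It does not vanish identically on the derived group, in which the commutator subgroup of $\sigma_0(\mathcal W_{F'})$ is Zariski dense. Hence $\Delta\circ\sigma_0$ is a non-zero continuous class function on the Galois group of $F'$.

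By Chebotarev's theorem, $\Delta\circ\sigma_0$ is non-zero at the Frobenius elements of a set of places $w'$ of positive Dirichlet density. The places of degree greater than one over $F$ have density zero. We can therefore choose $w'$, above a place $w$ of $F$, so that $F'_{w'}=F_w$, the group $\G$ is split at $w$, the subgroup $K_w$ is hyperspecial, and $\pi_w$ and $\sigma$ are unramified at $w$. Then $\pi_w=\pi(s_wq_w^\lambda)$, where $s_w\in S\cap\hat T_c$, and every weight of $S$ in $\hg$ which is trivial on $s_w$ is trivial on $S'$. In particular $\hg^{s_w}\subset\hg^h$. Since $\pi_w$ is unitary and non-trivial, Proposition~\ref{prop:split} and~\eqref{eq:zonotope} give
\[
\lambda\in\cC\cap C(\hg^{s_w})\subset\cC\cap C(\hg^h).\qedhere
\]
\end{proof}

We also need to relate $\Lambda(\pi_v)$ to the Langlands data of $\pi_v$. In characteristic greater than $3$, the next lemma follows from a more precise theorem of Gan, Harris and Sawin~\cite{GHS}. We give a proof valid in all characteristics, using the weak containment principle of~\cite{BLS}.

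\begin{lemma}\label{lem:langlands}
Let $\pi_v$ be the Langlands quotient of $\Ind_P^{G_v}(\tau\otimes\chi_\nu)$, where $\tau$ is tempered and $\nu\in\fa$. Then $\Lambda(\pi_v)=\nu+h/2$ for a triple centralized by $\nu$.
\end{lemma}

\begin{proof}
First let $\tau'$ be an irreducible tempered representation of $G_v$. Choose a place $w\ne v$ as in \S\ref{sec:split}. Any compact subset of $G_v\times G_w$, multiplied by a small enough compact open subgroup at the other places, injects into $Z$. So $L^2(Z)$ weakly contains the regular representation of $G_v\times G_w$. Hence there are constituents $\pi^{(n)}$ such that $\pi^{(n)}_v\otimes\pi^{(n)}_w$ converges to $\tau'\otimes\pi(1)$, where $\pi(1)$ is the tempered spherical representation with Satake parameter $1$.

In Proposition~\ref{prop:good}(1), $\lambda$ is orthogonal to $h=[N,N^-]$. Therefore $|\lambda(\pi^{(n)})|\le|\Lambda(\pi_w^{(n)})|\to0$. Now write $x(\pi_v^{(n)})=s_nQ_v^{\lambda_n+h_n/2}$. There are only finitely many possibilities for $(h_n,\hg^{s_n})$, so along a subsequence the triple may be taken constant and $s_n$ converges. In the limit, $x(\tau')=sQ_v^{h/2}$ for a triple centralized by $s\in\hat T_c$.

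Returning to the lemma, let $s_0Q_v^{\mu}\in\hat T$ represent the class of $\sigma_\tau(\gamma_v)$ in the dual Levi subgroup. For $z\in\C$, the subquotients of $\Ind_P^{G_v}(\tau\otimes\chi_{z\nu})$ have $x=s_0Q_v^{\mu+z\nu}$. They are tempered when $z=it$ with $t$ real. By the above, $\mu=h/2$ for a triple centralized by $s_0Q_v^{it\nu}$. For all but countably many $t$, the centralizer of this element in $\hg$ is contained in $\hg^\nu$. Choosing such a $t$, and then putting $z=1$, gives the lemma.
\end{proof}

\section{A convexity property of $\mathfrak{sl}_2$-triples}\label{sec:convex}

\begin{proposition}\label{prop:convex}
Assume that $\Phi$ is not of type $A_1$ or $C_n$ $(n\ge2)$. Let $(N,h,N^-)$ be a triple with $N$ neither zero nor regular, and let $\lambda\in C(\hg^h)$ centralize it. Then $\lambda+h/2\in\cC$.
\end{proposition}

Throughout the proof we assume that $h$ is dominant, and put $\fm=\hg^h$ and $\Lambda=\lambda+h/2$. By Lemma~\ref{lem:closure}, we may assume $\lambda\ne0$.

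\subsection{Reduction to even triples}
Let $\fm'$ be the sum of the even eigenspaces of $\operatorname{ad}h$, that is, the centralizer of $\exp(\pi ih)$. It contains $\fm$ and the triple, so $h/2\in C(\fm')$. Write $h/2$ as in~\eqref{eq:zonotope} and average over $W_\fm$. This group fixes $h$, permutes $\Phi_{\fm'}^+\setminus\Phi_\fm$, and has no non-zero fixed vector in the span of $\Phi_\fm$. We get
\[
h/2=\sum_{\alpha\in\Phi_{\fm'}^+\setminus\Phi_\fm}t_\alpha\alpha,\qquad|t_\alpha|\le\tfrac12.
\]
Adding $\lambda\in C(\fm)$ shows that $\Lambda\in C(\fm')$.

If $\fm'\ne\hg$, then a regular nilpotent element of $\fm'$ is centralized by a non-trivial semisimple element of $\hat G$, and so is not regular in $\hg$. In this case $C(\fm')\subset\cC$ by Lemma~\ref{lem:closure}, and we are done. We may thus assume that the triple is even. Then
\begin{equation}\label{eq:even}
h/2=\sum_{\alpha_i\notin\Phi_\fm}\omega_i.
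\end{equation}

\subsection{Classical types}
Here $\hg$ is $\mathfrak{sl}_d$ $(d\ge3)$, $\mathfrak{sp}_d$ $(d\ge6)$, or $\mathfrak{so}_d$ ($d\ge8$ even). Put $c=1,2,3$, respectively. We describe elements of $\fa$ by their multisets of eigenvalues on $\C^d$, and write $\preceq$ for majorization, which is compatible with unions of multisets. Let
\[
[k]=\{\tfrac{k-1}2,\tfrac{k-3}2,\dots,-\tfrac{k-1}2\}.
\]
Then $\eta=[d-c]\cup[c]$ and $\cC=\{x\in\fa:x\preceq\eta\}$. For $\mathfrak{so}_d$, the last equality uses that $\eta$ has a zero coordinate.

Call a multiset \emph{tight} if it is symmetric about $0$ and its consecutive elements differ by at most $1$. A tight multiset with $k$ elements is majorized by $[k]$. Moreover, $[k]\cup[d-k]\preceq\eta$ for $c\le k\le d-c$. It is therefore enough to majorize $\Lambda$ by a union of two tight multisets, each with at least $c$ elements.

The sizes of the Jordan blocks of $N$ all have the same parity. Let $k\ge2$ be the number of blocks and $a\ge2$ the largest size. For $j\in[a]$, let $k_j\ge1$ be the multiplicity of $j$ as an eigenvalue of $h/2$. Since $\lambda\in C(\fm)$, its eigenvalues on the corresponding eigenspace are majorized by $[k_j]$. For $\mathfrak{so}_d$ and $j=0$, they are even majorized by $[k_0-1]\cup[1]$. In all cases
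\[
\Lambda\preceq\Lambda_0:=\bigcup_{j\in[a]}(j+[k_j]).
\]

Suppose $k=2$. If the two blocks have different sizes, then $\lambda$ is scalar on each of them. It vanishes on the top eigenspace of $h$, which is a line, and it has trace zero. So $\lambda=0$, which was excluded. If the sizes are equal, then $\Lambda_0=[a+1]\cup[a-1]$ and $a-1=d/2-1\ge c$, as required.

Now suppose $k\ge3$. Then $k\ge c+1$, because $k$ is even for $\mathfrak{so}_d$.

\emph{Case 1: the blocks have even size.} The terms $j=\pm\frac12$ contribute $[k+1]\cup[k-1]$ to $\Lambda_0$. Hence $\Lambda_0$ is the union of $[k-1]$ and a tight multiset containing $[k+1]$.

\emph{Case 2: the blocks have odd size and $k_1\ge2$.} The term $j=0$ is $[k]$. The remaining terms form a tight multiset with at least four elements.

\emph{Case 3: the blocks have odd size and $k_1=1$.} The Jordan type is $(a,1^{k-1})$ with $a\ge3$. This does not occur in $\mathfrak{sp}_d$. In $\mathfrak{so}_d$, the better bound at $j=0$ gives $\Lambda\preceq[a]\cup[k-1]$. In $\mathfrak{sl}_d$, we use
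\[
[k]\cup\{1,-1\}\preceq[k+1]\cup[1]\qquad(k\ge3).
\]
This is immediate for $k=3,4$, and it passes from $k$ to $k+2$ on adjoining the outermost pairs. It shows that $\Lambda_0$ is majorized by the union of $[1]$ and the tight multiset $[k+1]\cup\{j\in[a]:|j|\ge2\}$.

\subsection{Exceptional types}
The triple lies in the proper Levi subalgebra $\fl=\hg^\lambda$, so $|h/2|\le|\rho_\fl|$ by Lemma~\ref{lem:closure}. As $\lambda$ is orthogonal to $h$,
\begin{equation}\label{eq:pythagoras}
|\Lambda|^2\le|\rho_\fm|^2+|h/2|^2.
\end{equation}
In type $G_2$ we have $|\rho_\fl|^2\le3/2$, whereas $|h/2|^2\ge2$ by~\eqref{eq:even}. So nothing remains to be proved in this type.

In the other types, the squared lengths of the $\omega_i^\vee$ are
\begin{align*}
F_4&:(1,3,6,2),&E_6&:(\tfrac43,2,\tfrac{10}3,6,\tfrac{10}3,\tfrac43),\\
E_7&:(2,\tfrac72,6,12,\tfrac{15}2,4,\tfrac32),&E_8&:(4,8,14,30,20,12,6,2).
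\end{align*}
The inequalities with index $i$ in the definition of $\cC$ hold on the ball of radius $r_i=\ip\eta{\omega_i^\vee}/|\omega_i^\vee|$. Thus $\cC$ contains the ball of radius $r=\min r_i$, which is computed from~\eqref{eq:coordinates} and listed below.

Recall that $|\rho|^2$ equals $n(n+1)(n+2)/12$ for $A_n$, $n(n-1)(2n-1)/6$ for $D_n$, $78$ for $E_6$, and $399/2$ for $E_7$. For the subsystems $B_3$ and $C_3$ of $F_4$ it equals $35/2$ and $14$, and for the other proper Levi subsystems of $F_4$ it is at most $5$. Also, $|\eta|^2=15$ for $D_5$ and $|\eta|^2=42$ for $E_6$. We set aside three cases:
\begin{enumerate}
\item[(a)] $\Phi=E_6$, $\Phi_\fl=D_5$, and $N$ is regular in $\fl$;
\item[(b)] $\Phi=E_7$, $\Phi_\fl=E_6$, and $N$ is regular in $\fl$;
\item[(c)] $\Phi=E_7$ and $\Phi_\fm=E_6$.
\end{enumerate}
In all other cases, Lemma~\ref{lem:closure} applied in $\fl$ gives $|h/2|^2\le b$, with $b$ as in the next table. If $|\rho_\fm|^2\le r^2-b$, we are done by~\eqref{eq:pythagoras}. The last column lists every remaining $\Phi_\fm$, together with the pair $(|\rho_\fm|^2,|h/2|^2)$, whose second entry is obtained from~\eqref{eq:even}.
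\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c|l}
&r^2&b&\\ \hline
F_4&\frac{49}2&\frac{35}2&B_3\,(\frac{35}2,2),\ \ C_3\,(14,4)\\
E_6&27&\frac{35}2&A_5\,(\frac{35}2,2),\ \ D_4\,(14,4)\\
E_7&\frac{147}2&55&D_6\,(55,2),\ \ D_5A_1\,(\frac{61}2,4),\ \ D_5\,(30,\frac{11}2\text{ or }\frac{19}2),\ \ A_6\,(28,\frac72)\\
E_8&\frac{529}2&\frac{399}2&E_7\,(\frac{399}2,2),\ \ D_7\,(91,4),\ \ E_6A_1\,(\frac{157}2,6),\ \ E_6\,(78,14)
\end{array}
\]
For $E_6$ we used that $\Phi_\fm$ is stable under the diagram involution, because $-h\in Wh$. Each pair has sum less than $r^2$, so again $\Lambda\in\cC$.

It remains to treat (a)--(c). By the weighted Dynkin diagrams in \cite[\S8.4]{CM}, $\Phi_\fm$ is $2A_1$ in (a) and $3A_1$ in (b). In (c) we have $h/2=\omega_7$. Hence $|\Lambda|^2\le31$ in (a), and $|\Lambda|^2\le159/2$ in (b) and (c). If $\omega_i^\vee$ is not minuscule, then $r_i^2\ge32$ in $E_6$ and $r_i^2\ge169/2$ in $E_7$. So we only have to bound $\ip\Lambda y$ when $y$ is conjugate to a minuscule coweight. The required bound is $6$ in $E_6$ and $21/2$ in $E_7$.

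Such a $y$ takes only the values $0,\pm1$ on roots. Its maximum on the polytope~\eqref{eq:zonotope} of a subsystem of type $A_1$, $D_5$, $E_6$ is therefore at most $\frac12$, $5$, $8$, respectively. Also $\ip{\omega_7}y\le\frac32$ in $E_7$. Thus $\ip\Lambda y\le5+1$ in (a), and $\ip\Lambda y\le8+\frac32$ in (b) and (c). This proves Proposition~\ref{prop:convex}.\qed

\section{Decay of matrix coefficients at an arbitrary place}\label{sec:decay}

Fix a place $v$ such that $G_v$ is not compact.

\begin{lemma}\label{lem:general}
Assume that $\G$ is not of type $A_1$ or $C_n$ $(n\ge2)$, and let $\pi$ be a constituent of $L^2_0(Z)$. Then every matrix coefficient of smooth vectors of $\pi_v$ is $O(\psi_\eta)$.
\end{lemma}

\begin{proof}
Write $\Lambda(\pi_v)=\lambda+h/2$ as in Proposition~\ref{prop:good}. If $N$ is regular, then $\lambda=0$ and $\Lambda(\pi_v)\in W\rho$. If $N=0$, then $\Lambda(\pi_v)=\lambda\in\cC$. In the remaining cases $\Lambda(\pi_v)\in\cC$ by Proposition~\ref{prop:convex}.

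Let $(P,\tau,\nu)$ be the Langlands data of $\pi_v$, with $P$ standard, so that $\nu$ is dominant. By Lemma~\ref{lem:langlands}, $\Lambda(\pi_v)=\nu+h'/2$ for a triple centralized by $\nu$. We claim that $\nu\in\cC$. If $\Lambda(\pi_v)\in\cC$, this is clear, since $\nu$ is the midpoint of the conjugate vectors $\nu\pm h'/2$.

Suppose then that $\Lambda(\pi_v)\in W\rho$. Conjugating, we obtain $\rho=\nu_1+h_1/2$, where $\nu_1\in W\nu$ centralizes a triple $(N_1,h_1,N_1^-)$. Then $[\rho,N_1]=N_1$ and $[\rho,N_1^-]=-N_1^-$. So $N_1$ is a sum of non-zero simple root vectors indexed by some set $I$, and $N_1^-$ is a combination of negative simple root vectors. It follows that $h_1$ lies in the span of $\{\alpha_i:i\in I\}$ and that $\ip{h_1}{\alpha_i^\vee}=2$ for $i\in I$. Thus $h_1/2$ is the half sum $\rho_I$ of the positive roots spanned by $I$.

The vector $\nu_1=\rho-\rho_I$ is dominant, so it equals $\nu$. Hence $P$ has type $I$ and $\chi_\nu=\delta_P^{1/2}$. By Frobenius reciprocity, the unnormalized Jacquet module along $P$ of the contragredient of $\pi_v$ has a quotient with unitary central character. If $P\ne G_v$, Casselman's formula for the asymptotics of matrix coefficients \cite[I.4]{Wa} then gives a coefficient which does not vanish at infinity. This contradicts the Howe--Moore theorem~\cite{HM}, as $\pi_v$ is unitary and non-trivial. So $P=G_v$ and $\nu=0$, which proves the claim.

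Finally, the coefficients of $\tau$ are bounded by multiples of the Harish-Chandra function of the Levi factor. By induction in stages, those of $\Ind_P^{G_v}(\tau\otimes\chi_\nu)$, and hence those of $\pi_v$, are $O(\varphi_\nu)$. We have $\varphi_\nu\le\psi_\nu\le\psi_\eta$ by~\eqref{eq:local} and the claim.
\end{proof}

\begin{lemma}\label{lem:typeC}
Assume that $\G$ is of type $A_1$ or $C_n$ $(n\ge2)$. Then the representation of $G_v$ on $L^2_0(Z)$ satisfies the hypothesis of Lemma~\ref{lem:radius} with $\theta=\eta$.
\end{lemma}

\begin{proof}
In type $A_1$ we have $\eta=0$, and $L^2_0(Z)$ is tempered at every place by \cite{Dr} and the Jacquet--Langlands correspondence~\cite{JL}. The required bound is then given by~\cite{CHH}.

Let $\G$ be of type $C_n$. The variety of maximal tori is rational, so by weak approximation there is a maximal $F$-torus containing a conjugate of our maximal $F_v$-split torus. Its long root groups generate a simply connected $F$-subgroup $\mathbf L$ of type $A_1^n$, which contains the torus. Thus $\mathbf L$ is a product of restrictions of scalars of groups of type $A_1$. Put $L_v=\mathbf L(F_v)$ and $Z_L=\mathbf L(\bA)/\mathbf L(F)$.

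Following~\cite{BS}, we show that $L^2(Z)$ is weakly contained in $L^2(Z_L)$ as a representation of $L_v$. Let $\phi\in C_c^\infty(Z)$, and put $\phi_l(z)=\phi(l^{-1}z)\overline{\phi(z)}$ for $l\in L_v$. Choose $w\ne v$ with $G_w$ not compact, and let $b_n\to\infty$ in $G_w$. For $z\in Z$, the integral $\int_{K_w}\phi_l(b_nkz)\,dk$ is the mean of $\phi_l(b_n\,\cdot)$ over a compact open set independent of $n$. By Howe--Moore it tends to $m(\phi_l)=\ip{l\phi}\phi$. Dominated convergence now gives
\[
\ip{l\phi}\phi=\lim_n\int_{K_w}\int_{Z_L}\phi(b_nkl^{-1}z)\overline{\phi(b_nkz)}\,dz\,dk.
\]
The convergence is uniform for $l$ in a compact set, since only finitely many functions $\phi_l$ then occur. The inner integrals are diagonal coefficients of $L^2(Z_L)$, so the weak containment follows.

By the case of type $A_1$, the restriction of $L^2_0(Z)$ to a non-compact simple factor of $L_v$ is supported on the union of the tempered dual and the trivial representation. It has no invariant vector by Howe--Moore, so it is tempered. Hence $L^2_0(Z)$ is tempered for $L_v$. The half sum of the positive long roots is $\omega_n=\xi$. By \cite{CHH} and the usual bound for the Harish-Chandra function of $L_v$ \cite[II.1.1]{Wa}, every smooth $u\in L^2_0(Z)$ satisfies
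\[
|\ip{gu}u|\ll_u(1+|y(g)|)^De^{-\ip\xi{y(g)}}
\]
for $g$ in the split torus. The Cartan decomposition extends this to $G_v$, and $e^{-\ip\xi{y(g)}}\ll\psi_\eta(g)$ by~\eqref{eq:local}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tau}]
Fix $g$ and $J$. By Lemmas~\ref{lem:general}, \ref{lem:typeC} and~\ref{lem:radius}, almost every constituent $\pi$ of $L^2_0(Z)$ satisfies
\[
\|\Av_{J_v}\pi_v(g_v)\Av_{J_v}\|\le[K_v:J_v]^2\psi_\eta(g_v)
\]
at every place where $G_v$ is not compact. At the other places $\psi_\eta=1$ and the inequality is trivial. Multiplying over all $v$, and taking the essential supremum over $\pi$, proves the first assertion. The second follows from the Cartan decomposition, \eqref{eq:kappa} and~\eqref{eq:local}.
\end{proof}

\section{Optimality of the exponent}\label{sec:sharp}

In this section $\G$ is split. We identify $Z$ with $\G(F)\backslash G$ by inversion. The residual representations attached to distinguished orbits are well known, see \cite{Mi,KO,He} and the references there. We include a direct construction in the one case that we need.

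\begin{lemma}\label{lem:residue}
Assume that $\G$ is not of type $A_n$ or $C_n$. There is a non-zero $K$-invariant $\phi\in L^2_0(Z)$ with $\ip{g\phi}\phi=\varphi_\eta(g)\|\phi\|_2^2$ for all $g\in G$.
\end{lemma}

\begin{proof}
In these types the subregular orbit of $\hg$ is distinguished, and $\eta=\rho-\omega_i$ for some $i$. The simple root $\beta=\alpha_i$ is the only positive root orthogonal to $\eta$. Let $R=\{\alpha\in\Phi:\ip\eta{\alpha^\vee}=1\}$; this set is stable under the reflection $s_\beta$.

The spherical Borel Eisenstein series $E(\Lambda)$, $\Lambda\in\fa\otimes\C$, has constant term
\[
\sum_{w\in W}c_w(\Lambda)e^{\ip{w\Lambda+\rho}H},\qquad c_w(\Lambda)=\prod_{\alpha>0,\ w\alpha<0}c(\ip\Lambda{\alpha^\vee}).
\]
Here $c(s)=\zeta^*(s)/\zeta^*(s+1)$, where $\zeta^*(s)=\zeta^*(1-s)$ is the completed zeta function of $F$. The function $c$ has a simple pole at $1$, is finite and non-zero at $2,3,\dots$, and satisfies $c(0)=-1$. Let $E^*$ and $c_w^*$ be obtained from $E$ and $c_w$ on multiplying by $\prod_{\alpha\in R}(\ip\Lambda{\alpha^\vee}-1)$. All the $c_w^*$ are holomorphic at $\eta$. So is $E^*$, because its cuspidal support is on the Borel subgroup \cite[I.4.10]{MW}.

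We have $c^*_{ws_\beta}(\eta)=-c^*_w(\eta)$, and hence $E^*(\eta)=0$. Therefore
\[
\phi=\frac{d}{dt}E^*(\eta+t\beta)\Big|_{t=0}
\]
is a Hecke eigenfunction with parameter $\eta$ at every place. It is not zero: if $w_0$ is the longest element of $W$, its constant term contains the non-zero term $2c_{w_0}^*(\eta)\ip{w_0\beta}He^{\ip{w_0\eta+\rho}H}$.

The function $c_w^*(\eta+t\beta)$ is divisible by $\prod_{\alpha\in R,\,w\alpha>0}t\ip\beta{\alpha^\vee}$. So $w$ can contribute to the constant term of $\phi$ only if $\{\alpha\in R:w\alpha>0\}$ is empty, or consists of one root $\gamma$ with $\ip\beta{\gamma^\vee}\ne0$. By Langlands' criterion \cite[I.4.11]{MW}, $\phi$ is square integrable provided that $\ip{w\eta}{\omega_j^\vee}<0$ for all such $w$ and all $j$.

Take a subregular triple $(N,2\eta,N^-)$. Then $N$ lies in the sum of the root spaces of the $\alpha^\vee$, $\alpha\in R$. If there is a root $\gamma$ as above, we can make the $\gamma^\vee$-component of $N$ vanish by conjugating with the $\mathrm{SL}_2(\C)$ attached to $\beta^\vee$, which centralizes $\eta$. Indeed, this component is a regular function on $\mathrm{SL}_2(\C)$ which transforms by a non-trivial character of the diagonal torus, while a nowhere vanishing regular function on $\mathrm{SL}_2(\C)$ is constant.

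Thus $wN$ may be assumed to lie in the sum of the negative root spaces. It then kills a lowest weight vector $u$ of weight $-\omega_j^\vee$ in an irreducible representation of $\hg$. By $\mathfrak{sl}_2$-theory, $-\ip{w\eta}{\omega_j^\vee}\ge0$. If equality held, the conjugated triple would kill $u$. It would lie in a proper parabolic subalgebra, and so in a proper Levi subalgebra, which is impossible since $N$ is distinguished. Hence $\phi\in L^2(Z)$. It is orthogonal to the constants because $\eta\notin W\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $\pi$ be a $K$-spherical constituent of $L^2_0(Z)$. By Proposition~\ref{prop:split}, or by \cite{Dr} in type $A_1$, its parameter at any place is $sq_v^\lambda$ with $\lambda\in\cC$. Its spherical function is bounded in modulus by $\varphi_\lambda$. Since $\nu\mapsto\varphi_\nu(g_v)$ is convex and $W$-invariant, $\varphi_\lambda\le\varphi_\eta$. Thus $\|\Av_K\,g\,\Av_K\|_0\le\varphi_\eta(g)$.

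Outside types $A_n$ and $C_n$, Lemma~\ref{lem:residue} gives the opposite inequality. In these two types, $\eta$ is conjugate to the half sum of the positive roots of a Levi subgroup of type $A_{n-1}$ or $C_{n-1}$. The continuous spectrum contains the representations induced from the unitary unramified characters of this Levi subgroup~\cite{MW}. So $L^2_0(Z)$ weakly contains the one induced from the trivial character, whose spherical function is $\varphi_\eta$. Together with~\eqref{eq:adelic}, this proves (1).

Suppose that (2) fails for some $\kappa'>\kappa$. Taking $f=\phi\otimes\bar\phi$, we find that for every $\phi\in C_c^\infty(Z)$ with mean zero and every place $v$,
\begin{equation}\label{eq:toofast}
|\ip{g\phi}\phi|\ll_\phi e^{-\kappa'\ip{2\rho}{y(g)}}\qquad(g\in G_v).
\end{equation}
If the rank is at least $2$, then $\kappa<1/2$ and we may assume $\kappa'\le1/2$. Lemma~\ref{lem:radius} with $\theta=(1-2\kappa')\rho$, combined with part (1), gives $\varphi_\eta\le\psi_\theta$ on $G_v$. By~\eqref{eq:local}, this implies $\ip\xi y\ge\kappa'\ip{2\rho}y$ for all dominant $y$, contrary to~\eqref{eq:kappa}.

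In type $A_1$, let $\phi$ be a non-zero smooth vector in an irreducible cuspidal representation; such a function has compact support. Since $\kappa'>1/2$, the bound~\eqref{eq:toofast} makes its spherical function square integrable at almost every place. This is impossible, because $\mathrm{SL}_2(F_v)$ has no spherical discrete series.
\end{proof}

\begin{remark}\label{rem:forms}
Groups of types $E_8$, $F_4$ and $G_2$ over $F$ are always split~\cite{Ha2}. A group of type $B_n$, $n\ge3$, is the spin group of an isotropic quadratic form, and so has a Levi subgroup of type $B_{n-1}$ over $F$. Inducing its trivial representation shows that, at a split place, $L^2_0(Z)$ weakly contains the spherical representation with parameter $\rho-(1,\dots,1,\frac12)$. The last argument, applied along $\omega_1^\vee$, then excludes every $\kappa'>1/(2n-1)$. Thus Theorem~\ref{thm:sharp}(2) holds for all groups of these four types.
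\end{remark}

\begin{thebibliography}{99}

\bibitem{BR} A.~I. Badulescu and P.~Roche, \emph{Global Jacquet--Langlands correspondence for division algebras in characteristic $p$}, Int. Math. Res. Not. (2017).

\bibitem{BM1} D.~Barbasch and A.~Moy, \emph{Whittaker models with an Iwahori fixed vector}, Contemp. Math. \textbf{177} (1994).

\bibitem{BM2} D.~Barbasch and A.~Moy, \emph{Unitary spherical spectrum for $p$-adic classical groups}, Acta Appl. Math. \textbf{44} (1996).

\bibitem{BT} F.~Bruhat and J.~Tits, \emph{Groupes r\'eductifs sur un corps local I}, Publ. Math. IH\'ES \textbf{41} (1972).

\bibitem{BLS} M.~Burger, J.-S. Li, and P.~Sarnak, \emph{Ramanujan duals and automorphic spectrum}, Bull. Amer. Math. Soc. \textbf{26} (1992).

\bibitem{BS} M.~Burger and P.~Sarnak, \emph{Ramanujan duals II}, Invent. Math. \textbf{106} (1991).

\bibitem{CS} W.~Casselman and F.~Shahidi, \emph{On irreducibility of standard modules for generic representations}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{31} (1998).

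\bibitem{dCHL} H.~del Castillo, G.~Henniart, and L.~Lomel\'{\i}, \emph{On generic representations of quasi-split reductive groups over local fields of positive characteristic}, arXiv:2412.00229.

\bibitem{ChS} K.~Y. Chan and G.~Savin, \emph{Iwahori component of the Gelfand--Graev representation}, Math. Z. \textbf{288} (2018).

\bibitem{CH} D.~Ciubotaru and M.~Harris, \emph{On the generalized Ramanujan conjecture over function fields}, arXiv:2204.06053.

\bibitem{COU} L.~Clozel, H.~Oh, and E.~Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. \textbf{144} (2001).

\bibitem{CM} D.~Collingwood and W.~McGovern, \emph{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

\bibitem{CHH} M.~Cowling, U.~Haagerup, and R.~Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988).

\bibitem{De} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES \textbf{52} (1980).

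\bibitem{Dr} V.~Drinfeld, \emph{Proof of the Petersson conjecture for $\mathrm{GL}(2)$ over a global field of characteristic $p$}, Funct. Anal. Appl. \textbf{22} (1988).

\bibitem{EMMV} M.~Einsiedler, G.~Margulis, A.~Mohammadi, and A.~Venkatesh, \emph{Effective equidistribution and property $(\tau)$}, J. Amer. Math. Soc. \textbf{33} (2020).

\bibitem{EMV} M.~Einsiedler, G.~Margulis, and A.~Venkatesh, \emph{Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces}, Invent. Math. \textbf{177} (2009).

\bibitem{GLR} D.~Gaitsgory, V.~Lafforgue, and S.~Raskin, \emph{The unramified Arthur--Ramanujan conjecture}, arXiv:2612.29494.

\bibitem{GHS} W.~T. Gan, M.~Harris, and W.~Sawin, \emph{Local parameters of supercuspidal representations}, with an appendix by R.~Beuzart-Plessis, Forum Math. Pi \textbf{12} (2024); arXiv:2109.07737.

\bibitem{GL} A.~Genestier and V.~Lafforgue, \emph{Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale}, arXiv:1709.00978.

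\bibitem{GMO} A.~Gorodnik, F.~Maucourant, and H.~Oh, \emph{Manin's and Peyre's conjectures on rational points and adelic mixing}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{41} (2008).

\bibitem{GR} B.~Gross and M.~Reeder, \emph{Arithmetic invariants of discrete Langlands parameters}, Duke Math. J. \textbf{154} (2010).

\bibitem{Ha1} G.~Harder, \emph{Minkowskische Reduktionstheorie \"uber Funktionenk\"orpern}, Invent. Math. \textbf{7} (1969).

\bibitem{Ha2} G.~Harder, \emph{\"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen III}, J. Reine Angew. Math. \textbf{274/275} (1975).

\bibitem{He} D.~G. Hegde, \emph{A simple construction of the automorphic residual spectrum}, arXiv:2608.19129.

\bibitem{HM} R.~Howe and C.~Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. \textbf{32} (1979).

\bibitem{JL} H.~Jacquet and R.~Langlands, \emph{Automorphic forms on $\mathrm{GL}(2)$}, Lecture Notes in Math. 114, Springer, 1970.

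\bibitem{KL} D.~Kazhdan and G.~Lusztig, \emph{Proof of the Deligne--Langlands conjecture for Hecke algebras}, Invent. Math. \textbf{87} (1987).

\bibitem{KO} D.~Kazhdan and A.~Okounkov, \emph{On the unramified Eisenstein spectrum}, arXiv:2203.03486.

\bibitem{LL} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. \textbf{147} (2002).

\bibitem{VL} V.~Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem{Li} J.-S. Li, \emph{The minimal decay of matrix coefficients for classical groups}, Harmonic analysis in China, Kluwer, 1995.

\bibitem{LZ} J.-S. Li and C.-B. Zhu, \emph{On the decay of matrix coefficients for exceptional groups}, Math. Ann. \textbf{305} (1996).

\bibitem{LS} H.~Y. Loke and G.~Savin, \emph{Rank and matrix coefficients for simply laced groups}, J. Reine Angew. Math. \textbf{599} (2006).

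\bibitem{Mac} I.~G. Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Ramanujan Institute, Madras, 1971.

\bibitem{Mi} S.~D. Miller, \emph{Residual automorphic forms and spherical unitary representations of exceptional groups}, Ann. of Math. \textbf{177} (2013).

\bibitem{MW} C.~M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.

\bibitem{MT} A.~Mohammadi and N.~Tamam, \emph{Property $(\tau)$ in positive characteristic}, arXiv:2202.03470.

\bibitem{Oh} H.~Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. \textbf{113} (2002).

\bibitem{OAI} OpenAI, \emph{Ramanujan--Arthur decompositions of cuspidal functions at full finite level}, preprint, 2026, \url{github.com/openai/math}.

\bibitem{Pr} G.~Prasad, \emph{Strong approximation for semi-simple groups over function fields}, Ann. of Math. \textbf{105} (1977).

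\bibitem{Re} M.~Reeder, \emph{Isogenies of Hecke algebras and a Langlands correspondence for ramified principal series representations}, Represent. Theory \textbf{6} (2002).

\bibitem{Sa} H.~Salmasian, \emph{Isolatedness of the minimal representation and minimal decay of exceptional groups}, arXiv:math/0505005.

\bibitem{Ta} M.~Tadi\'c, \emph{Geometry of dual spaces of reductive groups (non-archimedean case)}, J. Analyse Math. \textbf{51} (1988).

\bibitem{Wa} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu \textbf{2} (2003).

\end{thebibliography}

\end{document}
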